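\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\stm}[2]{\medskip\noindent\textbf{#1}: \textit{#2}\medskip}
\newcommand{\QED}{\hfill QED\medskip}

\begin{document}

\title{\uppercase{Spin-down and soliton resolution for\\ rigid charges without symmetry}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The Maxwell field is coupled to a rigid charged body that is free to translate and to rotate and has no prescribed symmetry. For every uniformly charged convex polyhedron, and for a residual set of smooth charge densities, the only radiationless motions are shown to be uniform translations. For these bodies every solution of finite energy resolves, in the global energy norm, into a soliton with slowly varying parameters and a free wave. The angular velocity and the acceleration tend to zero, and the body approaches the orientations in which its Trouton--Noble self-torque vanishes. Neither the charge nor the data need be small, and no Wiener condition is imposed. The smooth densities that do admit a radiationless rotation are shown to be dense.
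\end{abstract}

\section{Introduction}

Abraham's model of a rigid charge coupled to its own field \cite{Ab} is the setting for most rigorous work on radiation damping; see \cite{Sp}. One expects every solution of finite energy to separate into a soliton and outgoing radiation. For a \emph{spherically symmetric} charge density $\rho$ the following is known.

\begin{itemize}
\item If rotation is suppressed, the acceleration tends to zero and the solution is locally attracted to a soliton, under the Wiener condition $\hat\rho\neq0$ \cite{KS,IKM}. For small charge there is scattering in the energy norm \cite{IKS1}.
\item If the charge rotates while its center stays at rest, there is attraction to the solitons for small charge \cite{IKS2}, or under spectral conditions on $\rho$ \cite{Ku,KK1}.
\item If the charge both moves and rotates, the results concern data near a soliton: stability in three dimensions \cite{KK2} and asymptotic stability in two \cite{Ko}. Global attraction is listed as an open problem in \cite{KK1}.
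\end{itemize}

Spherical symmetry makes the density independent of the orientation. It also makes the far field a convolution with a fixed kernel, to which Wiener's Tauberian theorem can be applied. Both features are lost for other shapes, and new effects appear. A uniformly moving body exerts a torque on itself \cite{TN}, whose effect on ellipsoidal electrons was already discussed in \cite{Ab}. Some asymmetric distributions spin without radiating \cite{Go}, just as a spherical shell can orbit without radiating \cite{Sc}. In the dipole approximation a charged top may stop or may keep a residual spin \cite{Du}, and the asymmetric top is left there for further study. We know of no theorem on the long-time behavior of the full equations for a non-spherical body that moves and rotates.

In this paper we solve the global attraction problem for a moving and rotating charge of generic shape, and for an explicit class of shapes that contains all uniformly charged convex polyhedra. For these bodies every radiationless motion is a uniform translation (Theorems 1 and 2). As a consequence, every solution of finite energy stops rotating and resolves into a soliton and a free wave (Theorem 3). Mass, inertia tensor, total charge and energy are arbitrary. Spherical bodies, which can spin forever, are not covered, so the spherical case asked about in \cite{KK1} is not decided here.

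The main step replaces the Tauberian argument. We cut the world tube of the body by parallel null hyperplanes. If the motion is radiationless, the complex moments of the charge on the cuts are the same for all cuts. The growth of their generating function locates the corners of the body, so these cannot move relative to a fixed inertial frame.

Several ingredients have earlier sources. The passage from finite radiated energy to radiationless limits follows \cite{KS}. The detection of corners by complex exponentials is known from static and time-harmonic inverse problems \cite{Ik,BPS,Bl,BLX}, in which the support of the source does not move. Our test functions are waves of Bateman's type \cite{Ba}, and the outgoing wave is constructed in the translation representation of \cite{LP}.

\section{Notation}

We use Heaviside units with $c=1$. The dot product on $\C^3$ is bilinear, $\|\cdot\|$ is the norm of $L^2(\R^3)$, and $\hat f(k)=\int\exp(-ik\cdot x)f(x)\dd x$. The divergence-free part of a vector field $F$ is $F_\perp$. For $n\in S^2$, the orthogonal projection onto $n^\perp$ is $\Pi_n$.

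The free Maxwell group is $U(t)=\exp(-it\nabla\times)$. It is unitary on $L^2(\R^3;\C^3)$. If $F=F_\perp\in L^2$ and $|x(t)|\le\bar v|t|+C$ with $\bar v<1$, then
\begin{equation}\label{weak}
[U(t)F](\,\cdot+x(t))\rightharpoonup0\qquad(|t|\to\infty).
\end{equation}
Indeed, the pairing with a fixed field is a sum of two integrals $\int\exp(\pm i|k|t+ik\cdot x(t))h_\pm(k)\dd k$ with $h_\pm\in L^1$, and the Riemann--Lebesgue lemma applies on almost every ray.

A point of a compact convex set is \emph{exposed} if it is the unique maximizer of a linear functional. By Straszewicz's theorem \cite[\S18]{Ro}, a compact convex set in $\R^d$ is the closed convex hull of its exposed points.

\section{The Abraham model for a body of arbitrary shape}

\subsection{Kinematics}

The charge density in the body frame is a bounded real function $\rho\ne0$ supported in $\{|y|\le a\}$. The convex hull of its support is denoted by $K$.

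A \emph{motion} is a $C^1$ map $t\mapsto(q(t),R(t))\in\R^3\times SO(3)$. Its velocity is $v=\dot q$, and its angular velocity is defined by $\dot Ry=\omega\times Ry$. The material point $y$ is located at $X(t,y)=q(t)+R(t)y$. The charge and current densities are
\begin{equation}
\varrho(x,t)=\rho(R^T(x-q)),\qquad j(x,t)=\big(v+\omega\times(x-q)\big)\varrho(x,t).
\end{equation}
A \emph{uniform translation} is a motion with $v$ and $R$ constant.

A motion is \emph{admissible} if $|v|\le\bar v$ for some $\bar v\in(0,1)$, if $\omega$ is bounded, and if $v$ and $\omega$ are Lipschitz on $\R$. Points of the body may move faster than light. By the Arzel\`a--Ascoli theorem, admissible motions with common bounds and bounded $q(0)$ are precompact in $C^1_{\rm loc}$, and their limits are admissible. For $n\in S^2$ and $y,y'\in K$,
\begin{equation}\label{mem}
\big|(t-n\cdot X(t,y))-(t'-n\cdot X(t',y'))\big|\ge(1-\bar v)|t-t'|-2a .
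\end{equation}
So each null hyperplane meets the body during a time shorter than
\[
L=(2a+1)/(1-\bar v).
\]

\subsection{Equations of motion}

The body has bare mass $m>0$ and a positive definite inertia tensor $I$. Its momentum and spin are $p=mv/\sqrt{1-|v|^2}$ and $s=RIR^T\omega$. With $G=E+iB$, the equations are
\begin{gather}
\partial_tG=-i\nabla\times G-j,\qquad\nabla\cdot G=\varrho,\label{max}\\
\dot p=\int(\varrho E+j\times B)\dd x,\qquad
\dot s=\int(x-q)\times(\varrho E+j\times B)\dd x.\label{mech}
\end{gather}
A \emph{finite energy solution} has $q,R,p,s\in C^1(\R)$ and $G\in C(\R;L^2)$, and satisfies \eqref{max} in the sense of distributions.

\subsection{Solitons}

Let $|v|<1$, put $\rho_R=\rho\circ R^T$, and define $\phi$ by $\hat\phi=\hat\rho_R/(|k|^2-(k\cdot v)^2)$. The field carried by a uniform translation is $S_{v,R}(x-q(t))$, where
\begin{equation}
S_{v,R}=E+iB,\qquad E=-\nabla\phi+(v\cdot\nabla\phi)v,\qquad B=\nabla\phi\times v .
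\end{equation}
It solves \eqref{max}, and it depends continuously on $(v,R)$ in $L^2$. Since $E+v\times B=-(1-|v|^2)\nabla\phi$, the self-force is zero and the self-torque is
\[
\cN(v,R)=-(1-|v|^2)\int\rho_R\,x\times\nabla\phi\dd x .
\]
The function $W=\frac12(1-|v|^2)\int\rho_R\phi\dd x$ depends only on $V=R^Tv$, and it is real analytic for $|V|<1$. Plancherel's theorem gives
\[
\int E\times B\dd x=\frac1{(2\pi)^{3}}\int|\hat\phi|^2\Big[\big(|k|^2-(k\cdot v)^2\big)v-(1-|v|^2)(k\cdot v)k\Big]\dd k=-\nabla_vW .
\]
The scalar product of this vector with $v$ is $(2\pi)^{-3}\int|\hat\phi|^2|k\times v|^2\dd k\ge0$.

Turning the body with angular velocity $b$ changes $W$ at the rate $-b\cdot\cN$. This follows by an integration by parts for smooth $\rho$, and by approximation in general. As $W$ depends only on $R^Tv$, the rate also equals $-(b\times v)\cdot\nabla_vW$. Put $\cL(V)=-m\sqrt{1-|V|^2}-W(V)$. The total momentum $\cP=p+\int E\times B\dd x$ of the translating body therefore satisfies
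\begin{equation}\label{TN}
\cP(v,R)=R\,\nabla\cL(R^Tv),\qquad\cP\cdot v\ge m|v|^2,\qquad\cN=\cP\times v .
\end{equation}
The last formula is the Trouton--Noble torque. We call $(v,R)$ a \emph{soliton} if $\cN(v,R)=0$, that is, if the uniform translation also solves \eqref{mech}.

\section{The Cauchy problem}

\subsection{Existence and conservation laws}

\stm{Proposition 1}{All data with $G(0)\in L^2$ and $\nabla\cdot G(0)=\varrho(\cdot,0)$ launch a finite energy solution, which is unique if $\rho\in H^1$. Every finite energy solution conserves
\[
H=\sqrt{m^2+|p|^2}+\tfrac12\omega\cdot s+\tfrac12\|G\|^2\qquad\text{and}\qquad P=p+\int E\times B\dd x,
\]
and its motion is admissible.}

\textit{Proof.} We eliminate the field, as is done in \cite{KS} for translation and in \cite{AK} for rotation. Inserting $G(t)=U(t)G(0)-\int_0^tU(t-t')j(t')\dd t'$ into \eqref{mech} gives a Volterra system for $(q,R,p,s)$. The map $(q,R,p,s)\mapsto(\varrho,j)\in L^2$ is continuous, and it is locally Lipschitz if $\rho\in H^1$. Schauder's theorem gives a local solution, and Picard iteration gives uniqueness in the Lipschitz case. The divergence constraint is propagated by $\partial_t\varrho+\nabla\cdot j=0$.

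Mollifying \eqref{max} in space and passing to the limit gives
\[
\frac{\rm d}{{\rm d}t}\tfrac12\|G\|^2=-\int j\cdot E\dd x,\qquad
\frac{\rm d}{{\rm d}t}\int E\times B\dd x=-\dot p .
\]
The mechanical energy has derivative $v\cdot\dot p+\omega\cdot\dot s=\int j\cdot E\dd x$. So $H$ and $P$ are conserved. The energy bounds $p$, $s$ and $\|G\|$, and then \eqref{mech} bounds $\dot p$ and $\dot s$. Hence the solution extends to all times, and its motion is admissible.\QED

\subsection{The radiation amplitude}

For a real current $J$ put
\[
\Gamma[J]=\int U(-t)J_\perp(t)\dd t,\qquad
\cA[J](\tau,n)=\frac1{\sqrt8\,\pi}\,\partial_\tau\,\Pi_n\int J(x,\tau+n\cdot x)\dd x ,
\]
where the derivative is taken in the sense of distributions. A solution of \eqref{max} satisfies
\begin{equation}\label{duh}
U(-T)G_\perp(T)=G_\perp(0)-\Gamma[j1_{[0,T]}] .
\end{equation}

\stm{Lemma 1}{If $J$ is bounded and has compact support in space-time, then $\|\Gamma[J]\|=\|\cA[J]\|_{L^2(\R\times S^2)}$.}

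\textit{Proof.} Let $|D|=\sqrt{-\Delta}$. The real and imaginary parts of $\Gamma[J]$ have the same norms as $\int\cos(t|D|)J_\perp\dd t$ and $\int\sin(t|D|)J_\perp\dd t$. Therefore
\[
\|\Gamma[J]\|^2=\frac12\sum_\pm\Big\|\int\exp(\pm it|D|)J_\perp\dd t\Big\|^2
=\frac1{16\pi^3}\int_{S^2}\!\int_\R r^2\Big|\Pi_n\!\iint\exp\big(ir(t-n\cdot x)\big)J\dd x\dd t\Big|^2\dd r\dd n .
\]
Now apply Plancherel's theorem in $r$.\QED

Hence $\Gamma[J]\mapsto\cA[J]$ extends to a real-linear isometry $\cT$, defined on the closure of the set of all $\Gamma[J]$.

For an admissible motion, $f\in C_c^\infty(\R)$ and $|n|<1/\bar v$, define
\begin{equation}\label{Rdef}
\cR(f,n)=\iint\rho(y)\,(\dot X-n)\,f'(t-n\cdot X)\dd y\dd t .
\end{equation}
This is smooth in $n$. It is continuous under $L^1$ convergence of $\rho$ and $C^1_{\rm loc}$ convergence of motions with a common $\bar v$. For $|n|=1$ the integrand of $n\cdot\cR$ is a time derivative, so
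\[
\cR(f,n)=\Pi_n\cR(f,n)=-\sqrt8\,\pi\int\cA[j](\tau,n)f(\tau)\dd\tau .
\]
The motion is \emph{radiationless} if $\cR(f,n)=0$ for all $f$ and all $n\in S^2$. Uniform translations are radiationless, because for them $\int j(x,\tau+n\cdot x)\dd x$ does not depend on $\tau$. We call $\rho$ \emph{radiative} if it has no other admissible radiationless motion.

\section{Radiationless motions}

The motions in this section are admissible, but they need not satisfy \eqref{mech}.

\subsection{Cornered densities}

We call $\rho$ \emph{cornered} if $K$ is a polytope and, at each vertex $y_0$, there are a number $\sigma\ge0$ and a function $\rho_0$ with the following properties. First,
\begin{equation}\label{c1}
|\rho(y)|\le C|y-y_0|^\sigma,\qquad\lim_{\lambda\to\infty}\lambda^\sigma\rho(y_0+z/\lambda)=\rho_0(z)\quad\text{for a.e. }z .
\end{equation}
Second, for all $\beta\in\C^3$ with $\re\beta\cdot(y-y_0)<0$ on $K\setminus\{y_0\}$,
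\begin{equation}\label{c2}
\int\rho_0(z)\exp(\beta\cdot z)\dd z\ne0 .
\end{equation}

\stm{Lemma 2}{Let $Q\subset\R^3$ be a closed convex cone with interior points, and let $\re\beta\cdot z<0$ on $Q\setminus\{0\}$. Then $\int_Q\exp(\beta\cdot z)\dd z\neq0$.}

For polyhedral cones this amounts to the hyperbolicity of the adjoint curve of a convex polygon \cite{Kohn}. We give a direct proof.

\textit{Proof.} Write $\beta=\beta_1+i\beta_2$ and $\Sigma=Q\cap\{\beta_1\cdot z=-1\}$. Integration along rays shows that the integral is a positive multiple of $\int_\Sigma(1-i\beta_2\cdot z)^{-3}\dd A$. If $\beta_2\cdot z$ is constant on $\Sigma$, we are done. Otherwise let $[\xi_0,\xi_1]$ be its range. The integral is then a positive multiple of $\int_{\xi_0}^{\xi_1}\ell(\xi)(1-i\xi)^{-3}\dd\xi$, where the chord length $\ell$ is nonnegative and concave.

Such a function has the form $\ell=\int\Lambda_r\dd\nu(r)$. Here $\nu\neq0$ is a finite positive measure on $[\xi_0,\xi_1]$, and $\Lambda_r$ is the tent function with base $[\xi_0,\xi_1]$ and peak $1$ at $r$, one-sided if $r$ is an endpoint. Two integrations by parts give
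\[
\int_{\xi_0}^{\xi_1}\frac{\Lambda_r(\xi)\dd\xi}{(1-i\xi)^3}=\frac{\xi_1-\xi_0}{2(1-i\xi_0)(1-i\xi_1)}\cdot\frac1{1-ir}.
\]
The first factor does not depend on $r$, and the second has positive real part.\QED

This gives two families of cornered densities.
\begin{itemize}
\item[(A)] Let $D$ be a compact set whose convex hull is a polytope, and suppose that $D$ agrees with a convex body near each vertex. Let $h$ be continuous and nonzero at the vertices. Then $h1_D$ is cornered with $\sigma=0$, by Lemma 2. This includes every uniformly charged convex polyhedron.
\item[(B)] Let $K=\bigcap_i\{\ell_i\ge0\}$ be a polytope, with one affine function $\ell_i$ for each facet and exactly three facets at each vertex. Then $1_K\prod_i\ell_i^{k+1}$ is of class $C^k$ and is cornered. Indeed, the integral in \eqref{c2} is a nonzero multiple of $\prod_{l=1}^3(-\beta\cdot d_l)^{-k-2}$, where $d_1,d_2,d_3$ are the edge directions at the vertex.
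\end{itemize}

\subsection{Moments on null hyperplanes}

Fix $e\in S^2$ and put $\vartheta(t,y)=t-e\cdot X(t,y)$. The charge on the hyperplane $t=\tau+e\cdot x$ is the signed measure
\[
\dd\mu_\tau(x)=(\varrho-e\cdot j)(x,\tau+e\cdot x)\dd x .
\]
Let $t_\tau$ solve $t_\tau-e\cdot q(t_\tau)=\tau$. Then $\mu_\tau$ is supported within distance $a/(1-\bar v)$ of $q(t_\tau)$, and its total variation is bounded uniformly in $\tau$. For continuous $h$, a change of variables gives
\begin{equation}\label{cov}
\int f(\tau)\int h(x,\tau+e\cdot x)\dd\mu_\tau(x)\dd\tau=\iint\rho(y)\,\dot\vartheta\,h(X,t)\,f(\vartheta)\dd y\dd t .
\end{equation}
The same formula holds with $|\mu_\tau|$ on the left and $|\rho\dot\vartheta|$ on the right.

Let $\zeta\in\C^3\setminus\{0\}$ satisfy $\zeta\cdot\zeta=\zeta\cdot e=0$. For $k\geq 0$ define $M_k(\tau)=\int(\zeta\cdot x)^k\dd\mu_\tau$.

\stm{Lemma 3}{For a radiationless motion, each $M_k$ agrees almost everywhere with a polynomial.}

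\textit{Proof.} The smooth function $\Psi(n)=e\cdot\cR(f,n)$ vanishes on $S^2$. So $\Psi=(|n|^2-1)\Psi_1$ near $e$, with $\Psi_1$ smooth. Put $\partial=\zeta\cdot\nabla_n$. Since $\partial(\zeta\cdot n)=0$,
\[
\partial^k\Psi=(|n|^2-1)\partial^k\Psi_1+2k(\zeta\cdot n)\partial^{k-1}\Psi_1 ,
\]
and this vanishes at $n=e$. On the other hand $\partial(e\cdot n)=0$, so \eqref{Rdef} and \eqref{cov} give
\[
\partial^k\Psi(e)=(-1)^{k+1}\iint\rho\,\dot\vartheta\,(\zeta\cdot X)^kf^{(k+1)}(\vartheta)\dd y\dd t=(-1)^{k+1}\int M_kf^{(k+1)}\dd\tau .
\]
Thus $M_k^{(k+1)}=0$ as a distribution.\QED

We call $e$ \emph{active} if one of these polynomials is nonzero for some $\zeta$.

Next let $|u|<1$ and $\eta\in\R^3\setminus\{0\}$. Put $Z=X-ut$, and consider the circle
\[
C_{\eta,u}=\{e\in S^2:\eta\cdot e=\eta\cdot u\}.
\]
For $e$ on this circle set
\[
\zeta=\Pi_e\eta+i\,e\times\eta,\qquad\gamma=\frac{\zeta\cdot u}{1-e\cdot u},\qquad\kappa=\zeta+\gamma e .
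\]
Then $\zeta\neq0$, $\zeta\cdot\zeta=\zeta\cdot e=0$ and $\re\gamma=\eta\cdot e$. Consequently
\begin{equation}\label{kap}
\re\kappa=\eta,\qquad\kappa\cdot(x-ut)=\zeta\cdot x-\gamma(t-e\cdot x).
\end{equation}

\stm{Lemma 4}{Let the motion be radiationless, let $e\in C_{\eta,u}$, and suppose that $Z$ is bounded on $\R\times K$. Then there is a function $\Phi$ such that
\begin{equation}\label{star}
\iint\rho(y)\,\dot\vartheta\,\exp(\lambda\kappa\cdot Z)f(\vartheta)\dd y\dd t=\Phi(\lambda)\int f\dd\tau
\end{equation}
for all $\lambda>0$ and $f\in C_c^\infty(\R)$. If $e$ is not active, then \eqref{star} holds with $\Phi=0$, whether or not $Z$ is bounded.}

\textit{Proof.} By Lemma 3, $\int(\zeta\cdot x-\gamma\tau)^k\dd\mu_\tau$ agrees almost everywhere with a polynomial in $\tau$. This polynomial is zero if $e$ is not active. If $Z$ is bounded, the polynomial is bounded by \eqref{kap}, so it is constant. Sum the exponential series and use \eqref{cov}.\QED

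\subsection{The contribution of a corner}

The next lemma shows that the growth of $\Phi$ detects whether the body touches a given extreme position.

\stm{Lemma 5}{Let $\rho$ be cornered, $t_0\in\R$ and $z_0\in\R^3$. Consider the condition
\begin{equation}\label{exp}
\eta\cdot Z(t,y)<\eta\cdot z_0\qquad\text{whenever }y\in K\text{ and }Z(t,y)\ne z_0 .
\end{equation}
{\rm(a)} Suppose that \eqref{exp} holds for all $t$ and that $z_0\notin Z(t_0,K)$. For every $e\in C_{\eta,u}$, the identity \eqref{star} implies $|\Phi(\lambda)|\le C\exp(\lambda\eta\cdot z_0-\lambda\delta)$ with some $\delta>0$.\\
{\rm(b)} Suppose that \eqref{exp} holds for $|t-t_0|\le L$ and that $z_0\in Z(t_0,K)$. For all but at most two $e\in C_{\eta,u}$, the identity \eqref{star} implies $|\Phi(\lambda)|\ge c\lambda^{-3-\sigma}\exp(\lambda\eta\cdot z_0)$ for large $\lambda$, with some $c>0$ and $\sigma\geq0$.}

\textit{Proof.} After a translation in space and time we may assume $t_0=0$ and $z_0=0$. This multiplies $\Phi$ by $\exp(-\lambda\kappa\cdot z_0)$. Since $\vartheta=(1-e\cdot u)t-e\cdot Z$,
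\begin{equation}\label{once}
\vartheta=0\ \text{ and }\ Z=0\quad\Longrightarrow\quad t=0 .
\end{equation}
Below, $f\ge0$ has integral one and is supported in $(-\delta,\delta)$. By \eqref{cov} we have $\iint|\rho\dot\vartheta|f(\vartheta)\dd y\dd t\le C$, uniformly in $f$.

(a) By \eqref{exp} and \eqref{once}, $\eta\cdot Z<0$ on the compact set $\{\vartheta=0\}\subset\R\times K$. So $\eta\cdot Z\le-\delta$ on $\{|\vartheta|\le\delta\}$ for some $\delta>0$. The claim follows from \eqref{star}.

(b) Let $Z(0,y_0)=0$. By \eqref{exp}, $\eta\cdot R(0)(y-y_0)<0$ on $K\setminus\{y_0\}$. Since $K$ is a polytope, $y_0$ is a vertex, and for some $c_0>0$
\begin{equation}\label{lin}
\eta\cdot R(0)(y-y_0)\le-2c_0|y-y_0|\qquad(y\in K).
\end{equation}
Put $v_0=\dot X(0,y_0)$. The function $t\mapsto\eta\cdot Z(t,y_0)$ has a maximum at $0$, so $\eta\cdot v_0=\eta\cdot u$. The plane of the circle $C_{\eta,u}$ thus contains both $u$ and $v_0$. If $e\cdot v_0=1$ held at three points of the circle, then $x\cdot v_0=1$ would hold on the whole plane. This would give $|v_0|=1=u\cdot v_0$, which is impossible because $|u|<1$. With at most two exceptions we therefore have $\dot\vartheta(0,y_0)=1-e\cdot v_0\ne0$. Fix such an $e$.

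By the implicit function theorem there are $\varepsilon,\delta>0$ and an open ball $Y$ around $y_0$ with two properties. The sign of $\dot\vartheta$ is constant on $O=(-\varepsilon,\varepsilon)\times Y$. For $|\tau|\le\delta$ and $y\in Y$, the equation $\vartheta(t,y)=\tau$ has exactly one solution $t=\Theta(\tau,y)$ in $(-\varepsilon,\varepsilon)$, and $\Theta$ is $C^1$. Define
\[
w(y)=\kappa\cdot Z(\Theta(0,y),y),\qquad
\beta=\nabla w(y_0)=R(0)^T\kappa+\big(\kappa\cdot(v_0-u)\big)\nabla_y\Theta(0,y_0).
\]
Then $w(y_0)=0$ and $\re\beta=R(0)^T\eta$. By \eqref{lin} we can shrink $Y$ so that $\re w(y)\le-c_0|y-y_0|$ on $Y\cap K$.

By \eqref{mem}, the set $\{|\vartheta|\le1\}\subset\R\times K$ lies in $\{|t|\le L\}$. By \eqref{exp} and \eqref{once}, $\eta\cdot Z<0$ on the compact set $\{\vartheta=0\}\setminus O$. After decreasing $\delta$ we get $\eta\cdot Z\le-\delta$ on $\{|\vartheta|\le\delta\}\setminus O$. This region contributes at most $C\exp(-\lambda\delta)$ to \eqref{star}, uniformly in $f$. On $O$ we use $\vartheta$ in place of $t$ as the variable of integration. Letting $f$ tend to the Dirac mass at $0$, we obtain
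\[
\Big|\Phi(\lambda)\mp\int_Y\rho(y)\exp(\lambda w(y))\dd y\Big|\le C\exp(-\lambda\delta).
\]
Substitute $y=y_0+z/\lambda$. By \eqref{c1} and dominated convergence,
\[
\lambda^{3+\sigma}\Phi(\lambda)\longrightarrow\pm\int\rho_0(z)\exp(\beta\cdot z)\dd z .
\]
The limit is nonzero by \eqref{c2}.\QED

\subsection{Rigidity}

\stm{Lemma 6}{If $\rho$ is cornered and the motion is radiationless, then $q(t)-ut$ is bounded on $\R$ for some $u$ with $|u|\le\bar v$.}

\textit{Proof.} \emph{Case 1: there are at least three active directions.} Let $e$ be active, choose $\zeta$ accordingly, and let $M_k$ be the first nonzero moment. Put $b(\tau)=\zeta\cdot q(t_\tau)$. Almost everywhere,
\[
\int(\zeta\cdot x-b)^k\dd\mu_\tau=M_k,\qquad
\int(\zeta\cdot x-b)^{k+1}\dd\mu_\tau=M_{k+1}-(k+1)bM_k .
\]
Both left sides are bounded. So $M_k$ is a nonzero constant, and $b$ differs from a polynomial by a bounded function. As $b$ is Lipschitz, $b(\tau)-\gamma'\tau$ is bounded for some $\gamma'\in\C$. Hence the curve $(t,q(t))$ stays at bounded distance from
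\[
\{(t,x)\in\R^4:\zeta\cdot x=\gamma'(t-e\cdot x)\}.
\]
This is a two-dimensional subspace that contains $(1,e)$. For three distinct directions the vectors $(1,e)$ are linearly independent, so the three subspaces do not all coincide. The curve stays at bounded distance from their intersection, which must then be a line $\R(1,u)$. Clearly $|u|\le\bar v$.

\emph{Case 2: there are at most two active directions.} For $T>L$ let $\mathcal W_T$ be the convex hull of the points $(t,X(t,y))$ with $|t|\le T$ and $y\in K$. Each exposed point of $\mathcal W_T$ has the form $(t_0,X(t_0,y_0))$. Let it be exposed by the functional $\eta\cdot x-\alpha t$, and suppose that $|t_0|\le T-L$.

Then $|\alpha|<|\eta|$. Otherwise, replacing $t_0$ by $t_0-L\operatorname{sgn}\alpha$ would increase the functional by at least $|\alpha|((1-\bar v)L-2a)>0$. So Lemma 5(b) applies, with $\alpha\eta/|\eta|^2$ in the role of $u$. But by Lemma 4, \eqref{star} holds with $\Phi=0$ for all but at most two points of the circle. This is a contradiction.

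All exposed points therefore have $|t_0|>T-L$. By Straszewicz's theorem, $\mathcal W_T$ lies within a distance independent of $T$ from the segment joining $(-T,q(-T))$ to $(T,q(T))$. Let $u_T$ be the slope of this segment. Then $|u_T|\le\bar v$, and $|q(t)-q(0)-u_Tt|\le C$ for $|t|\le T$. Take for $u$ a limit point of $u_T$ as $T\to\infty$.\QED

\stm{Theorem 1}{Every cornered density is radiative. In particular, a uniformly charged convex polyhedron has no admissible radiationless motion other than uniform translation.}

\textit{Proof.} Consider a radiationless motion, and take $u$ from Lemma 6. The closed convex hull $\cK$ of $Z(\R\times K)$ is compact. Let $z_0$ be a point of $\cK$ exposed by $\eta$. Choose times $t_k$ with $\max_K\eta\cdot Z(t_k,\cdot)\to\eta\cdot z_0$.

A subsequence of the motions $(q(t+t_k)-ut_k,R(t+t_k))$ converges in $C^1_{\rm loc}$. For the limit motion, $Z^*(t,y)=\lim Z(t+t_k,y)$ maps $\R\times K$ into $\cK$, and $z_0\in Z^*(0,K)$. So \eqref{exp} holds for all $t$, both for $Z$ and for $Z^*$.

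By Lemma 4 the original motion satisfies \eqref{star} for every $e\in C_{\eta,u}$. The shift by $t_k$ changes $\vartheta$ only by a constant. The shifted motions and their limit therefore satisfy \eqref{star} \emph{with the same $\Phi$}. Lemma 5(b), applied to the limit, gives a direction $e$ for which
\[
|\Phi(\lambda)|\ge c\lambda^{-3-\sigma}\exp(\lambda\eta\cdot z_0)\qquad\text{for large }\lambda .
\]
Lemma 5(a), applied to the original motion, now forces $z_0\in Z(t,K)$ for every $t$.

Thus the polytope $Z(t,K)\subset\cK$ contains all exposed points of $\cK$, and so it equals $\cK$ for every $t$. Each of its vertices moves continuously within a finite set and is therefore at rest. The vertices affinely span $\R^3$. Hence $R(t)$ and $q(t)-ut$ are constant.\QED

\subsection{Smooth densities}

Let $\mathcal D$ be the Fr\'echet space of real $C^\infty$ functions supported in $\{|y|\le a\}$.

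\stm{Theorem 2}{The radiative densities form a dense $G_\delta$ subset of $\mathcal D$. Its complement is also dense.}

\textit{Proof.} For an integer $N\ge2$ let $F_N$ be the set of $\rho\in L^1(\{|y|\le a\})$ that have a radiationless motion with these properties: $q(0)=0$; $|v|\le1-1/N$; $|\omega|\le N$; $v$ and $\omega$ are $N$-Lipschitz; and
\[
\max_{|t|\le N}\big(|v(t)-v(0)|+|\omega(t)|\big)\ge1/N .
\]
A bounded density fails to be radiative exactly when it lies in some $F_N$. Each $F_N$ is closed in $L^1$, by compactness of these motions and continuity of \eqref{Rdef}.

Suppose that $F_N\cap\mathcal D$ has interior points in $\mathcal D$. Then it contains a set $\{\rho'\in\mathcal D:\|\rho'-\rho\|_{C^k}<r\}$ whose center $\rho$ is supported in the open ball $\{|y|<a\}$. Choose a polytope inside this ball that contains the support of $\rho$ in its interior. After a small perturbation of its facets, exactly three of them meet at each vertex. Let $\psi\in C^k$ be the density (B) of this polytope. For small $\varepsilon>0$, all sufficiently fine mollifications of $\rho+\varepsilon\psi$ lie in $F_N$. Hence $\rho+\varepsilon\psi\in F_N$. But $\rho+\varepsilon\psi$ is cornered, which contradicts Theorem 1. Baire's theorem now gives the first assertion.

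The second assertion uses rotating distributions of the kind studied in \cite{Go}. Finite sums $\rho=\sum_l\rho_l$ of Fourier modes in the azimuthal angle about the axis $e_3$ are dense in $\mathcal D$. For such a sum put
\[
\rho^\Omega=\rho_{0}+\sum_{l\ne0}\rho_l^\Omega,\qquad\rho_l^\Omega=\big(1+(l\Omega)^{-2}\Delta\big)^2\rho_l .
\]
Then $\rho^\Omega\to\rho$ in $\mathcal D$ as $\Omega\to\infty$. Let $\rho^\Omega$ rotate with $q=0$ and $\omega=\Omega e_3$. A mode $l\neq0$ contributes
\[
\Omega\exp(-il\Omega\tau)\,e_3\times\int x\,\rho_l^\Omega(x)\exp(-il\Omega\,n\cdot x)\dd x
\]
to $\int j(x,\tau+n\cdot x)\dd x$. This is zero, because the Fourier transform of $\rho_l^\Omega$ vanishes to second order on $|k|=|l\Omega|$. The mode $l=0$ contributes a constant. So the rotation is radiationless.\QED

\section{Scattering}

In this section $\rho$ is radiative, and a finite energy solution is fixed.

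\subsection{Relaxation of the motion}

\stm{Proposition 2}{The amplitude $\cA_+=\cA[j1_{[0,\infty)}]$ belongs to $L^2(\R\times S^2)$. As $T\to\infty$, we have $\omega(T)\to0$, and $v(T+t)-v(T)\to0$ locally uniformly in $t$.}

\textit{Proof.} By \eqref{duh}, Lemma 1 and conservation of energy, the amplitudes $\cA[j1_{[0,T]}]$ are bounded in $L^2$. By \eqref{mem}, on each bounded $\tau$-interval they equal $\cA_+$ once $T$ is large. So $\cA_+\in L^2$.

Put $\theta_T(n)=T-n\cdot q(T)$, which tends to infinity uniformly in $n$. Given $T_k\to\infty$, a subsequence of the motions $(q(T_k+t)-q(T_k),R(T_k+t))$ converges in $C^1_{\rm loc}$. For large $k$, the functional \eqref{Rdef} of the $k$-th motion equals
\[
-\sqrt8\,\pi\int\cA_+(\tau+\theta_{T_k}(n),n)f(\tau)\dd\tau ,
\]
and this tends to zero in $L^2(S^2)$. For the limit motion, $\cR(f,n)$ thus vanishes for almost every $n\in S^2$, and by continuity for every $n$. So the limit is a uniform translation. The sequence $T_k$ was arbitrary, which proves the claim.\QED

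\subsection{The outgoing wave}

Write $S_T=S_{v(T),R(T)}(\,\cdot-q(T))$.

\stm{Proposition 3}{There is a divergence-free $G_+\in L^2$ with $\|G(T)-S_T-U(T)G_+\|\to0$ as $T\to\infty$.}

\textit{Proof.} Let $\bar j^T$ be the current of the uniform translation that has the position, orientation and velocity of the body at time $T$. Put $j^T=j$ for $t\le T$ and $j^T=\bar j^T$ for $t>T$. The field $S_T(\,\cdot-(t-T)v(T))$ solves \eqref{max} with the current $\bar j^T$. Duhamel's formula and \eqref{weak} therefore show that $\Gamma[\bar j^T1_{[T,t]}]\rightharpoonup U(-T)(S_T)_\perp$ as $t\to\infty$. The field $G(T)-S_T$ is divergence-free, so \eqref{duh} gives
\begin{equation}\label{GT}
U(-T)\big(G(T)-S_T\big)=G_\perp(0)-\Gamma_T,\qquad
\Gamma_T=\mathop{\text{w-lim}}_{t\to\infty}\Gamma[j^T1_{[0,t]}] .
\end{equation}
The isometry $\cT$ is weakly continuous, and its domain is weakly closed. Hence $\cT\Gamma_T=\cA[j^T1_{[0,\infty)}]$.

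Let $T>L$. If $\tau<\theta_T(n)-a$, the hyperplane $t=\tau+n\cdot x$ meets the supports of $j$ and $j^T$ only before time $T$. In this region $\cT\Gamma_T=\cA_+$.

If $\tau>\theta_T(n)-a-1$, the hyperplane meets the supports of $j^T$ and $\bar j^T$ only after time $T-L$. Since $\cA[\bar j^T]=0$, in this region $\cT\Gamma_T=\cA[(j-\bar j^T)1_{[T-L,T]}]$. By Lemma 1,
\[
\|\cT\Gamma_T-\cA_+\|_{L^2(\R\times S^2)}\le\int_{T-L}^T\|j(t)-\bar j^T(t)\|\dd t+\|\cA_+\|_{L^2(\{\tau\ge\theta_T(n)-a\})}.
\]
The first term tends to zero by Proposition 2, because rigid displacements act continuously on $L^2$. The second tends to zero because $\cA_+\in L^2$. So $\Gamma_T$ converges in norm, and by \eqref{GT} we can take $G_+=G_\perp(0)-\lim\Gamma_T$.\QED

\subsection{Convergence to the solitons}

\stm{Theorem 3}{Let $\rho$ be cornered, or let it belong to the dense $G_\delta$ set of Theorem 2. More generally, let $\rho$ be radiative. For every finite energy solution of \eqref{max}, \eqref{mech} there are a divergence-free $G_+\in L^2$ and a vector $P_+\in\R^3$ such that the following holds as $t\to\infty$.
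\begin{itemize}
\item[\rm(i)] $\|G(t)-S_{v(t),R(t)}(\,\cdot-q(t))-U(t)G_+\|\to0$.
\item[\rm(ii)] $\omega(t)$, $\dot\omega(t)$ and $\dot v(t)$ tend to zero.
\item[\rm(iii)] Every limit point of $(v(t),R(t))$ is a soliton with momentum $P_+$. If $P_+=0$, then $v(t)\to0$. Otherwise $v(t)/|v(t)|\to P_+/|P_+|$.
\item[\rm(iv)] The velocity $v(t)$ converges, unless $|P_+|$ belongs to an at most countable set that depends only on $\rho$ and $m$.
\end{itemize}
The corresponding statements hold as $t\to-\infty$.}

\textit{Proof.} Part (i) is Proposition 3, and $\omega\to0$ by Proposition 2.

In the coordinates $x-q(t)$, the charge density and the field $S_{v(t),R(t)}$ range over compact subsets of $L^2$. In the same coordinates the free wave tends weakly to zero, by \eqref{weak}. Inserting (i) into \eqref{mech} therefore gives
\[
\dot p=o(1),\qquad\dot s=\cN(v(t),R(t))+o(1).
\]
Integrate the second relation over $[t,t+1]$. Proposition 2 gives $s(t+1)-s(t)=\cN(v(t),R(t))+o(1)$. Since $s\to0$, it follows that $\cN(v(t),R(t))\to0$ and $\dot s\to0$. As $\dot s=\omega\times s+RIR^T\dot\omega$, this proves (ii).

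Next insert (i) into the conserved momentum $P$. The cross terms vanish in the limit, and the momentum of the free wave is constant. With $G_+=E_++iB_+$ we obtain
\[
\cP(v(t),R(t))\to P_+:=P-\int E_+\times B_+\dd x .
\]
So every limit point of $(v,R)$ has $\cN=0$ and $\cP=P_+$. The rest of (iii) follows from \eqref{TN} and $\cP(0,R)=0$.

For (iv) we may assume $P_+\neq0$, and it remains to show that $|v(t)|$ converges. The limit points of $V(t)=R(t)^Tv(t)$ form a compact connected set on which $|\nabla\cL|=|P_+|$. For large $N$ this set lies in
\[
\mathcal C_N=\{V:\ 1/N\le|V|\le1-1/N,\ \ V\times\nabla\cL(V)=0\}.
\]
We use three standard facts \cite{BM}: a compact subanalytic set is a finite union of connected analytic submanifolds; its image under an analytic map is subanalytic; and compact sets defined by finitely many analytic equations and inequalities are subanalytic.

On any submanifold contained in $\mathcal C_N$ we have ${\rm d}\cL=|\nabla\cL|\,{\rm d}|V|$, and hence ${\rm d}|\nabla\cL|\wedge{\rm d}|V|=0$. By Sard's theorem the image of $\mathcal C_N$ under $V\mapsto(|\nabla\cL(V)|,|V|)$ has area zero. It is therefore a finite union of points and analytic curves. Such a set contains vertical segments over only finitely many abscissas. Take the union of these finite sets over $N$. If $|P_+|$ lies outside this union, the interval of limit points of $|v(t)|$ is a single point.

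Finally, the equations and the notion of a radiationless motion are invariant under time reversal. This gives the statements for $t\to-\infty$.\QED

\section{Open problems}

For a uniformly charged cube, Theorem 3 says that the rotation dies out for every mass, charge and initial field of finite energy. By \eqref{TN}, motion along a symmetry axis of the cube is a soliton at every speed. We have not determined which solitons are stable.

We do not claim that $R(t)$ converges, and we give no rates. In the dipole approximation a plane rotator slows down like $t^{-1/2}$ \cite{Du}, so its angle has no limit. We expect the same for rotation about the direction of $P_+$. We also do not know whether the exceptional set in Theorem 3(iv) can be removed. For discontinuous $\rho$ we have not proved uniqueness of solutions, but Theorem 3 applies to all of them.

Theorem 2 shows that the radiative densities have empty interior in $\mathcal D$, so that ``residual'' cannot be improved to ``open and dense''. It would be useful to have explicit criteria for smooth convex shapes. The first case to decide is Abraham's homogeneous ellipsoid with three different axes. Bodies of revolution need a larger family of final states, since they can spin about their axis without radiating.

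Lemma 3 does not use rigidity. It may therefore also help to exclude radiationless motions of deformable bodies, or of bound systems of several bodies.

\end{document}
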